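\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem*{problem}{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\vv}[1]{\mathbf{#1}}
\DeclareMathOperator{\rem}{rem}
\DeclareMathOperator{\ev}{ev}

\title{Multiplication Embeddings of Constant Rate over the Integers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{94A62, 11G20, 14G50, 15A69, 68Q17}
\keywords{Reverse multiplication-friendly embedding, subrank, polynomial multiplication, modular curve, weak approximation, black-box ring}

\begin{document}

\begin{abstract}
A reverse multiplication-friendly embedding obtains $k$ independent products from one product of polynomials, using only linear maps before and after. Embeddings with polynomials of length $O(k)$ are known over finite fields and Galois rings, where the construction is adapted to a given prime. In this paper it is shown that length $O(k)$ can be achieved over the integers, so that the same two integer matrices serve for all rings. Equivalently, polynomial multiplication has linear subrank over $\Z$. For products of $D$ factors the length is at most $58D^3k$. The proof approximates $p$-adic points of a modular curve by rational data, and cancels the resulting error exactly by a second polynomial product. Finally, it is shown that linear length is impossible with nonnegative coefficients.
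\end{abstract}

\maketitle

\section{Introduction}

Let $R$ be a nonzero commutative ring, let $R[z]_{<n}$ be the module of polynomials of degree less than $n$, and let $\vv{a}*\vv{b}$ be the componentwise product of $\vv{a},\vv{b}\in R^k$. If $R$ is a field with at least $k$ elements, then interpolation and evaluation give linear maps $\varphi\colon R^k\to R[z]_{<k}$ and $\psi\colon R[z]\to R^k$ such that
\begin{equation}\label{eq:basic}
  \psi\bigl(\varphi(\vv{a})\varphi(\vv{b})\bigr)=\vv{a}*\vv{b}
  \qquad\text{for all }\vv{a},\vv{b}\in R^k.
\end{equation}
Identities of this form allow a protocol which multiplies in one large extension ring to carry out many multiplications in the base ring at once. This is their role in secure computation \cite{BMN18,CCXY,CRX}, where they are called reverse multiplication-friendly embeddings. In algebraic complexity theory they give lower bounds for the subrank \cite{Strassen} of polynomial multiplication.

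\begin{definition}\label{df:embedding}
Let $D\geq2$. A $D$-linear map $\mu\colon(R^k)^D\to R^k$ \emph{embeds in length $n$ over $R$} if there are $R$-linear maps $\varphi\colon R^k\to R[z]_{<n}$ and $\psi\colon R[z]\to R^k$ with
\[
  \mu(\vv{a}_1,\dots,\vv{a}_D)=\psi\bigl(\varphi(\vv{a}_1)\cdots\varphi(\vv{a}_D)\bigr)
  \qquad\text{for all }\vv{a}_1,\dots,\vv{a}_D\in R^k.
\]
The map $(\vv{a}_1,\dots,\vv{a}_D)\mapsto\vv{a}_1*\dots*\vv{a}_D$ is denoted by $\pi$, and the least length in which it embeds is denoted by $\rho_D(k,R)$.
\end{definition}

We always have $\rho_D(k,R)\geq k$, because $\varphi$ has a left inverse. Small residue fields prevent interpolation from attaining this bound. Nevertheless, Cascudo, Cramer, Xing and Yuan \cite{CCXY} and, independently, Block, Maji and Nguyen \cite{BMN18} proved that $\rho_2(k,\F_q)=O(k)$ for every finite field. They used curves with many points, reversing the method of Chudnovsky and Chudnovsky \cite{Chud}. Cramer, Rambaud and Xing \cite{CRX} lifted the result to Galois rings, in particular to $\Z/p^\ell\Z$, and Escudero, Hong, Liu, Xing and Yuan \cite{EHLXY} treated products of $D$ factors.

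In all these constructions the maps $\varphi$ and $\psi$ depend on the prime. This dependence is not allowed when the ring is given as a black box \cite{CFIK}, or when its characteristic is unknown. An embedding which works for every ring is the same thing as an embedding over $\Z$. Here the best bound that we know of in the literature is
\begin{equation}\label{eq:behrend}
  \rho_2(k,\Z)\leq k\exp\bigl(O(\sqrt{\log k})\bigr).
\end{equation}
It is obtained by sending the unit vectors to monomials whose exponents form a progression-free set of Behrend \cite{Behrend}; see \cite{BMN17} for embeddings of this combinatorial kind. Does the linear bound survive over $\Z$? To our knowledge this question has remained open.

We show that it does: $\rho_2(k,\Z)\leq462k$, and $\rho_D(k,\Z)\leq58D^3k$ in general. The order of growth in $k$ is optimal.

The large primes are handled by interpolation, and the small primes by a separate identity. Combining two such solutions by means of coprime denominators is a technique from black-box secret sharing \cite{CF,CX}. In that setting it suffices to solve the problem modulo the small primes, since the conditions are rank conditions. For \eqref{eq:basic} it does not suffice. The Chinese remainder theorem gives the identity only modulo some integer, and the error term is a bilinear map with no evident short embedding.

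The new step is a way of controlling this error. We take the embeddings at all small primes from one curve over $\Q$, and represent the functions on this curve by polynomials with rational coefficients. The $p$-adic points of evaluation then become $p$-adic polynomials, which can be approximated by rational ones. Although the approximation destroys the identity, the error is a linear function of a single polynomial product. This linear function tends to zero $p$-adically, while the denominators of the factors stay bounded. Eventually the error therefore has an integral embedding of its own.

In Section~\ref{sec:integral} we state the main theorem and reduce it to the small primes. Section~\ref{sec:approx} contains the approximation argument, and Section~\ref{sec:curves} supplies its input from modular curves. In Section~\ref{sec:applic} we draw some consequences and show that cancellation cannot be avoided. Section~\ref{sec:conclusion} lists the questions which our method leaves open.

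Throughout, $D\geq2$ is an integer. For a finite set $S$ of primes, $\Z_S$ is the ring of rational numbers whose denominators have no prime factor in $S$. Thus a rational number lies in $\Z_S$ if and only if it lies in $\Z_p$ for all $p\in S$. For a monic polynomial $f$ we write $\rem_f(h)$ for the remainder of $h$ on division by $f$. This remainder is linear in $h$ and, for fixed degrees, its coefficients are integer polynomials in the coefficients of $f$ and $h$. In Definition~\ref{df:embedding} only the values of $\psi$ on $R[z]_{<Dn}$ matter, and we let $\psi$ vanish on all higher monomials.

\section{Embeddings over the Integers}\label{sec:integral}

Our main result is the following.

\begin{theorem}\label{th:main}
For all $k\geq1$ and $D\geq2$,
\[
  \rho_D(k,\Z)\leq33D(D^2+D+1)k\leq58D^3k.
\]
In particular $\rho_2(k,\Z)\leq462k$.
\end{theorem}

Most of the work goes into a version in which large primes may occur in the denominators. It is proved at the end of Section~\ref{sec:curves}.

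\begin{theorem}\label{th:local}
Let $k\geq2$ and let $S$ be the set of primes $p\leq k$. Over $\Z_S$ we have $\pi=\mu_1+\mu_2$, where $\mu_1$ and $\mu_2$ both embed in length $33Dk$.
\end{theorem}

Two elementary lemmas take us from Th.~\ref{th:local} to Th.~\ref{th:main}.

\begin{lemma}\label{le:interpolation}
The map $\bigl((k-1)!\bigr)^D\pi$ embeds in length $k$ over $\Z$.
\end{lemma}

\begin{proof}
For $1\leq i\leq k$ put $\ell_i(z)=\prod_{j\neq i}(z-j)$, where $j$ runs from $1$ to $k$. The integer $\ell_i(i)=\pm(i-1)!\,(k-i)!$ divides $(k-1)!$. Define
\[
  \varphi(\vv{a})=\sum_{i=1}^ka_i\ell_i,\qquad
  \psi(h)=\left(\Bigl(\frac{(k-1)!}{\ell_i(i)}\Bigr)^{D}h(i)\right)_{i=1}^k.
\]
The value of $\varphi(\vv{a})$ at $i$ is $a_i\ell_i(i)$, which gives the assertion.
\end{proof}

\begin{lemma}\label{le:sum}
If $\nu_0,\nu_1,\nu_2$ embed in length $n$ over $R$, then every $R$-linear combination of them embeds in length $(D^2+D+1)n$.
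\end{lemma}

\begin{proof}
Let $(\varphi_r,\psi_r)$ be an embedding of $\nu_r$. Put $L=Dn$ and
\[
  \varphi=\varphi_0+z^L\varphi_1+z^{(D+1)L}\varphi_2.
\]
The values of $\varphi$ have degree less than $(D+1)L+n=(D^2+D+1)n$. We have
\[
  \varphi(\vv{a}_1)\cdots\varphi(\vv{a}_D)=\sum_{i+j\leq D}z^{(i+(D+1)j)L}g_{ij},
\]
where $g_{ij}$ collects the terms in which $\varphi_1$ is used $i$ times and $\varphi_2$ is used $j$ times. Each $g_{ij}$ has degree less than $L$, and the integers $i+(D+1)j$ are distinct. Hence each $g_{ij}$ can be read off as a block of coefficients of the product. The polynomials $g_{00}$, $g_{D0}$ and $g_{0D}$ are the products formed with $\varphi_0$, $\varphi_1$ and $\varphi_2$ alone. It remains to apply $\psi_0,\psi_1,\psi_2$ to these three blocks and to take the required combination.
\end{proof}

\begin{proof}[Proof of Th.~\ref{th:main}]
The case $k=1$ is trivial. For $k\geq2$ take $\mu_1,\mu_2$ from Th.~\ref{th:local}. Their embeddings involve finitely many coefficients from $\Z_S$. Clearing denominators, we obtain a positive integer $b$ with no prime factor in $S$ such that $b\mu_1$ and $b\mu_2$ embed in length $33Dk$ over $\Z$.

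The integer $c=\bigl((k-1)!\bigr)^D$ has all its prime factors in $S$. So there are $\alpha,\beta\in\Z$ with $\alpha b+\beta c=1$, and
\[
  \pi=\beta(c\pi)+\alpha(b\mu_1)+\alpha(b\mu_2).
\]
Lemmas~\ref{le:interpolation} and~\ref{le:sum} now give the first inequality. The second one follows from $D^2+D+1\leq\frac74D^2$.
\end{proof}

\section{From $p$-adic to Rational Embeddings}\label{sec:approx}

In this section $V$ is a $\Q$-subspace of $\Q[z]_{<M}$. Let $V^D\subseteq\Q[z]_{<DM}$ be the span of all products of $D$ elements of $V$. For a prime $p$ we put $V_p=V\otimes\Q_p$ and $V_p^D=V^D\otimes\Q_p$.

The next definition describes a $p$-adic embedding which is obtained from $V$ by taking remainders. The space $V$ is required to be rational, but all the other data may depend on $p$.

\begin{definition}\label{df:frame}
A \emph{$p$-adic frame of type $(k,e)$} for $V$ consists of
\begin{itemize}
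\item a monic polynomial $f_0\in\Z_p[z]$ of degree $e$ and monic quadratic polynomials $f_1,\dots,f_k\in\Q_p[z]$,
\item elements $w_1,\dots,w_{2k}\in V_p$,
\item linear forms $\tau_1,\dots,\tau_k\colon\Q_p[z]_{<2}\to\Q_p$ with $\tau_j(1)=1$,
\item a linear map $\Psi\colon\Q_p[z]_{<e}\to\Q_p^k$ which takes $\Z_p[z]_{<e}$ into $\Z_p^k$,
\end{itemize}
subject to the following conditions:
\begin{enumerate}[(F1)]
\item $\rem_{f_j}(w_i)=\delta_{ij}$ and $\rem_{f_j}(w_{k+i})=\delta_{ij}z$ for $1\leq i,j\leq k$;
\item $\rem_{f_0}(w_i)\in\Z_p[z]$ for $1\leq i\leq k$;
\item $\Psi\bigl(\rem_{f_0}(h)\bigr)=\bigl(\tau_j(\rem_{f_j}(h))\bigr)_{j=1}^k$ for all $h\in V_p^D$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{th:approx}
Let $S$ be a nonempty finite set of primes, and suppose that $V$ has a $p$-adic frame of type $(k,e)$ for every $p\in S$. Then over $\Z_S$ we have $\pi=\mu_1+\mu_2$, where $\mu_1$ embeds in length $e$ and $\mu_2$ embeds in length $M$.
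\end{theorem}

\begin{proof}
We mark the data of the frame at $p$ by an additional index $p$. Define a linear map $\eta_p\colon\Q_p[z]_{<DM}\to\Q_p^k$ by
\begin{equation}\label{eq:etap}
  \eta_p(h)=\bigl(\tau_{p,j}(\rem_{f_{p,j}}(h))\bigr)_{j=1}^k-\Psi_p\bigl(\rem_{f_{p,0}}(h)\bigr).
\end{equation}
By (F3) it vanishes on $V_p^D$. We also fix a positive integer $\Delta$ such that
\begin{equation}\label{eq:Delta}
  \Delta w_{p,i}\in\Z_p[z]\qquad\text{for all $p\in S$ and $1\leq i\leq k$}.
\end{equation}

Consider the set of all tuples
\[
  \omega=(f_0,\dots,f_k;\,w_1,\dots,w_{2k};\,\tau_1,\dots,\tau_k;\,\Psi;\,\eta)
\]
with rational coefficients in which
\begin{itemize}
\item the $f_j$ are monic of degrees $e,2,\dots,2$, and the $w_i$ lie in $V$;
\item the $\tau_j$ are linear forms on $\Q[z]_{<2}$ with $\tau_j(1)=1$;
\item $\Psi\colon\Q[z]_{<e}\to\Q^k$ is linear;
\item $\eta\colon\Q[z]_{<DM}\to\Q^k$ is linear and vanishes on $V^D$.
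\end{itemize}
No other condition is imposed, so this set is a finite-dimensional affine space over $\Q$. The frame at $p$, together with $\eta_p$, is a $\Q_p$-point $\omega_p$ of this space. Since $\Q$ is dense in $\prod_{p\in S}\Q_p$, there is a sequence of rational tuples $\omega$ which converges $p$-adically to $\omega_p$ for all $p\in S$ simultaneously. The limits below are taken along this sequence.

First we restore the first half of (F1) exactly. Define
\[
  r\colon V\to\bigl(\Q[z]_{<2}\bigr)^k\cong\Q^{2k},\qquad
  r(v)=\bigl(\rem_{f_j}(v)\bigr)_{j=1}^k.
\]
By (F1), the $2k\times2k$ matrix with columns $r(w_1),\dots,r(w_{2k})$ tends $p$-adically to the identity matrix, when the basis of $\Q^{2k}$ is suitably ordered. It is therefore eventually invertible, and its inverse tends to the identity as well. Consequently there are rational linear combinations $v_1,\dots,v_k\in V$ of the $w_i$ such that
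\begin{equation}\label{eq:exact}
  \rem_{f_j}(v_i)=\delta_{ij}\qquad(1\leq i,j\leq k),
\end{equation}
and such that $v_i\to w_{p,i}$ in $V_p$ for every $p\in S$.

Next we define the error map $\varepsilon\colon\Q[z]_{<DM}\to\Q^k$ by
\begin{equation}\label{eq:error}
  \varepsilon(h)=\bigl(\tau_j(\rem_{f_j}(h))\bigr)_{j=1}^k-\Psi\bigl(\rem_{f_0}(h)\bigr)-\eta(h).
\end{equation}
Its matrix depends polynomially on $\omega$. By \eqref{eq:etap} it tends to zero $p$-adically for every $p\in S$.

The ring $\Z_p$ is open in $\Q_p$. Hence, far enough along the sequence, all of the following have coefficients in $\Z_p$ for each $p\in S$, and therefore in $\Z_S$:
\begin{equation}\label{eq:integral}
  f_0,\qquad\Psi,\qquad\rem_{f_0}(v_i),\qquad\Delta v_i,\qquad\Delta^{-D}\varepsilon.
\end{equation}
For $f_0$ and $\Psi$ this follows from the definition of a frame. For the next two entries it follows from (F2) and \eqref{eq:Delta}. For the last entry it holds because $\Delta$ is fixed and $\varepsilon\to0$. We fix such a tuple $\omega$.

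Put $v(\vv{a})=\sum_ia_iv_i$. Given $\vv{a}_1,\dots,\vv{a}_D$, let $h=v(\vv{a}_1)\cdots v(\vv{a}_D)$. By \eqref{eq:exact}, the remainder of $h$ modulo $f_j$, for $j\geq1$, is the constant equal to the $j$-th component of $\vv{a}_1*\dots*\vv{a}_D$. Moreover $\tau_j(1)=1$, and $\eta(h)=0$ because $h\in V^D$. Thus \eqref{eq:error} gives the exact identity
\begin{equation}\label{eq:two}
  \vv{a}_1*\dots*\vv{a}_D=\Psi\bigl(\rem_{f_0}(h)\bigr)+\varepsilon(h).
\end{equation}
Let $\mu_1$ and $\mu_2$ be the two terms on the right, viewed as functions of $\vv{a}_1,\dots,\vv{a}_D$. Reduction modulo $f_0$ respects products, so $\mu_1$ is embedded in length $e$ by
\[
  \varphi_1=\rem_{f_0}\circ\,v,\qquad\psi_1=\Psi\circ\rem_{f_0}.
\]
The map $\mu_2$ is embedded in length $M$ by
\[
  \varphi_2=\Delta v,\qquad\psi_2=\Delta^{-D}\varepsilon.
\]
By \eqref{eq:integral} all four maps are defined over $\Z_S$.
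\end{proof}

\begin{remark}
The rationality of $V$ is used through the map $\eta$. The two sides of (F3) agree only on $V_p^D$, and their difference $\eta_p$ need not be small on the whole of $\Q_p[z]_{<DM}$. It can be subtracted because the annihilator of $V_p^D$ has a rational basis. This is the reason why we cannot start from unrelated curves at the different primes.
\end{remark}

\section{Frames from Modular Curves}\label{sec:curves}

We now construct one space $V$ which has frames at all small primes.

\begin{theorem}\label{th:frames}
Let $k\geq2$ and put
\begin{equation}\label{eq:parameters}
  m=10k+5,\qquad e=Dm+1,\qquad M=12k+5+2e.
\end{equation}
There is a subspace $V\subseteq\Q[z]_{<M}$ which has a $p$-adic frame of type $(k,e)$ for every prime $p\leq k$.
\end{theorem}

The proof relies on four published results, which we state in the form needed.

\begin{enumerate}[(C1)]
\item Let $N\geq5$ be a prime. The modular curve $X_0(N)$ has genus $g\leq(N+1)/12$. It has a smooth projective model over $\Z[1/N]$ with geometrically connected fibres, and the cusp $\infty$ is a section of this model \cite{Igusa,DR}.
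\item For every prime $p\neq N$, the fibre of this model at $p$ has at least $(p-1)(N+1)/12$ points over $\F_{p^2}$, namely the supersingular points \cite{Ihara,TVZ}.
\item A smooth, projective, geometrically connected curve of genus $g$ over a finite field has a closed point of degree $r$ for every $r\geq4g+3$ \cite[Cor.~5.2.10]{Stich}.
\item Let $X$ be a smooth projective curve over a principal ideal domain, with geometrically connected fibres of genus $g$ and a section $\infty$. For $s\geq2g-1$ the module $H^0(X,\mathcal{O}(s\infty))$ is free of finite rank, and its formation commutes with base change. This follows from the vanishing of $H^1$ on the fibres \cite[Th.~III.12.11]{Hart}.
\end{enumerate}
We also use a standard consequence of the Riemann--Roch theorem. On a curve of genus $g$ over a field, let $Z$ be an effective divisor not containing $\infty$. Then the restriction map
\begin{equation}\label{eq:RR}
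  H^0(\mathcal{O}(s\infty))\longrightarrow H^0(Z,\mathcal{O}_Z)
\end{equation}
is surjective if $s\geq2g-1+\deg Z$, and injective if $s<\deg Z$.

Let $S$ be the set of primes $p\leq k$. By Bertrand's postulate we can fix a prime $N$ with $24k+23\leq N\leq48k+46$. Then $N$ is invertible in $\Z_S$. Let $X$ be the model in (C1), base changed to $\Z_S$. Its genus satisfies $g\leq4k+3$, so that \eqref{eq:parameters} gives
\begin{equation}\label{eq:inequalities}
  m\geq2g-1+2k,\qquad e\geq4g+3,\qquad M\geq2g-1+2(e+2k).
\end{equation}
Put $L_s=H^0(X,\mathcal{O}(s\infty))$ and $A=\bigcup_sL_s$. Thus $A$ is the ring of regular functions on $X\setminus\infty$, and $L_sL_{s'}\subseteq L_{s+s'}$.

The first lemma provides $p$-adic evaluation points for all $p\in S$, and places all of them among the zeros of one function over $\Q$.

\begin{lemma}\label{le:points}
There is a nonzero $u\in L_M$ with the following property. For every $p\in S$ there are finite \'etale $\Z_p$-algebras $B_{p,0},\dots,B_{p,k}$ and surjective $\Z_p$-algebra homomorphisms $\ev_{p,j}\colon A\otimes\Z_p\to B_{p,j}$ such that:
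\begin{enumerate}[(i)]
\item $B_{p,0}$ is the ring of integers of the unramified extension of $\Q_p$ of degree $e$, and $B_{p,1},\dots,B_{p,k}$ have rank $2$;
\item $\ev_{p,j}(u)=0$ for $0\leq j\leq k$;
\item the map $L_m\otimes\Z_p\to\prod_{j=1}^kB_{p,j}$ is surjective;
\item the map $\ev_{p,0}\colon L_{Dm}\otimes\Z_p\to B_{p,0}$ has a $\Z_p$-linear left inverse.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $p\in S$. By (C2), the fibre $X_{\F_p}$ has at least $2k+1$ points over $\F_{p^2}$ other than $\infty$. Their Frobenius orbits have size $1$ or $2$, so we can select $k$ disjoint Frobenius-stable pairs. These pairs define disjoint reduced divisors $Z_{p,1},\dots,Z_{p,k}$ of degree $2$. By (C3) there is also a closed point $Z_{p,0}$ of degree $e$. As $e>2$, it is different from $\infty$ and from the points already chosen. The divisor $Z_p'=\sum_{j=0}^kZ_{p,j}$ is reduced and has degree $e+2k$.

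Apply \eqref{eq:RR} to $2Z_p'$, using (C4) and \eqref{eq:inequalities}. This gives an element of $L_M/pL_M$ which has a simple zero at every point of $Z_p'$. By the Chinese remainder theorem there is a single $u\in L_M$ which reduces to these elements for all $p\in S$. In particular $u\neq0$.

Let $P$ be a point of $Z_p'$. Since $X$ is smooth and the reduction of $u$ has a simple zero at $P$, the subscheme $u=0$ of $X_{\Z_p}$ is \'etale over $\Z_p$ at $P$. By Hensel's lemma, $P$ lifts to a point of this subscheme with values in the unramified extension of $\Z_p$ having the same residue field as $P$.

Let $B_{p,j}$ be the product of these unramified extensions over the points of $Z_{p,j}$, and let $\ev_{p,j}$ be evaluation at the lifted points. Then (i) and (ii) hold, and modulo $p$ the map $\ev_{p,j}$ is restriction to $Z_{p,j}$. By \eqref{eq:RR} and Nakayama's lemma, each $\ev_{p,j}$ is surjective. The same argument proves (iii), because $m\geq2g-1+2k$.

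Finally $Dm<e$, so the map in (iv) is injective modulo $p$ by \eqref{eq:RR}. A homomorphism of free $\Z_p$-modules of finite rank which is injective modulo $p$ has a left inverse.
\end{proof}

The second lemma replaces functions on $X$ by polynomials, and evaluation by division with remainder. We extend each $\ev_{p,j}$ to a map $A\otimes\Q_p\to B_{p,j}\otimes\Q_p$.

\begin{lemma}\label{le:polynomials}
There is a $\Q$-linear map $\iota\colon A\otimes\Q\to\Q[z]_{<M}$, and for all $p\in S$ and $0\leq j\leq k$ there are monic polynomials $f_{p,j}\in\Z_p[z]$ and isomorphisms of $\Q_p$-algebras
\begin{equation}\label{eq:identify}
  B_{p,j}\otimes\Q_p\cong\Q_p[z]/(f_{p,j}),
\end{equation}
under which
\begin{enumerate}[(i)]
\item $\ev_{p,j}(x)$ corresponds to the class of $\iota(x)$ for all $x\in A\otimes\Q_p$;
\item $B_{p,0}$ corresponds to $\Z_p[z]/(f_{p,0})$.
\end{enumerate}
\end{lemma}

\begin{proof}
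Let $E$ be the quotient of $A\otimes\Q$ by the radical of the ideal $(u)$. The function $u$ is nonzero and has a pole of order at most $M$ at $\infty$, so its divisor of zeros has degree at most $M$. Hence $E$ is a product of number fields with $\dim_\Q E\leq M$. The algebra $B_{p,j}\otimes\Q_p$ is reduced and $\ev_{p,j}(u)=0$. Therefore $\ev_{p,j}$ induces a surjection
\begin{equation}\label{eq:surjection}
  E\otimes\Q_p\longrightarrow B_{p,j}\otimes\Q_p.
\end{equation}

By surjectivity of $\ev_{p,0}$ and the Chinese remainder theorem, there is $\theta_0\in A$ whose image generates the residue field of $B_{p,0}$ for every $p\in S$. All elements of the coset $\theta_0+\bigl(\prod_{p\in S}p\bigr)A$ share this property. The image of this coset in the $\Q$-vector space $E$ is Zariski dense, since $A$ spans $E$. The generators of the \'etale $\Q$-algebra $E$ form a nonempty Zariski open set. So the coset contains an element $\theta$ whose image generates $E$.

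For $x\in A\otimes\Q$ let $\iota(x)$ be the unique polynomial of degree less than $\dim_\Q E$ such that $x=\iota(x)(\theta)$ in $E$. Let $f_{p,j}$ be the characteristic polynomial of $\ev_{p,j}(\theta)\in B_{p,j}$ over $\Z_p$. By \eqref{eq:surjection} this element generates $B_{p,j}\otimes\Q_p$. Sending $z$ to it therefore defines an isomorphism \eqref{eq:identify}, and (i) holds. For $j=0$ it generates $B_{p,0}/pB_{p,0}$ by the choice of $\theta$, so (ii) follows from Nakayama's lemma.
\end{proof}

\begin{proof}[Proof of Th.~\ref{th:frames}]
Put $V=\iota(L_m\otimes\Q)$ and fix $p\in S$. We use the polynomials $f_{p,j}$ of Lemma~\ref{le:polynomials}, which have degrees $e,2,\dots,2$. We identify the two sides of \eqref{eq:identify}, and represent residue classes by remainders.

By Lemma~\ref{le:points}(iii) there are $x_1,\dots,x_{2k}\in L_m\otimes\Z_p$ with
\[
  \ev_{p,j}(x_i)=\delta_{ij},\qquad\ev_{p,j}(x_{k+i})=\delta_{ij}z\qquad(1\leq i,j\leq k).
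\]
Here $z$ stands for $\ev_{p,j}(\theta)$, which lies in $B_{p,j}$. Put $w_i=\iota(x_i)\in V_p$. Condition (F1) follows from Lemma~\ref{le:polynomials}(i). Since $\ev_{p,0}(x_i)\in B_{p,0}$, condition (F2) follows from Lemma~\ref{le:polynomials}(ii).

For $j\geq1$ the element $1$ is nonzero in $B_{p,j}/pB_{p,j}$, so there is a $\Z_p$-linear form $\tau_j\colon B_{p,j}\to\Z_p$ with $\tau_j(1)=1$. By Lemma~\ref{le:points}(iv) there is a $\Z_p$-linear map $\Psi\colon B_{p,0}\to\Z_p^k$ such that
\begin{equation}\label{eq:Psi}
  \Psi\bigl(\ev_{p,0}(x)\bigr)=\bigl(\tau_j(\ev_{p,j}(x))\bigr)_{j=1}^k
  \qquad\text{for all }x\in L_{Dm}\otimes\Z_p.
\end{equation}
Extend $\tau_j$ and $\Psi$ by $\Q_p$-linearity. Then \eqref{eq:Psi} holds on $L_{Dm}\otimes\Q_p$. By Lemma~\ref{le:polynomials}(ii), $\Psi$ takes $\Z_p[z]_{<e}$ into $\Z_p^k$.

It remains to check (F3), and it suffices to do so for $h=\iota(y_1)\cdots\iota(y_D)$ with $y_1,\dots,y_D\in L_m\otimes\Q_p$. The product $x=y_1\cdots y_D$ lies in $L_{Dm}\otimes\Q_p$. As $\ev_{p,j}$ is a ring homomorphism, Lemma~\ref{le:polynomials}(i) gives
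\[
  \rem_{f_{p,j}}(h)=\ev_{p,j}(x)\qquad(0\leq j\leq k).
\]
Thus (F3) is \eqref{eq:Psi}.
\end{proof}

\begin{proof}[Proof of Th.~\ref{th:local}]
Combine Theorems~\ref{th:frames} and~\ref{th:approx}. For $k\geq2$ and $D\geq2$ the two lengths satisfy
\[
  e\leq M=12k+7+2D(10k+5)\leq8Dk+25Dk=33Dk.\qedhere
\]
\end{proof}

\section{Applications of Integral Embeddings}\label{sec:applic}

For simplicity we take $D=2$ in this section. An embedding of $\pi$ over $\Z$ is given by integer matrices $(\varphi_{sj})$ and $(\psi_{is})$ satisfying
\begin{equation}\label{eq:matrices}
  \sum_{s,t}\psi_{i,s+t}\,\varphi_{sj}\,\varphi_{tl}=
  \begin{cases}1&\text{if $i=j=l$},\\0&\text{otherwise}.\end{cases}
\end{equation}
Such matrices act on tuples from any abelian group. This gives a black-box form of the theorem.

\begin{corollary}\label{co:blackbox}
For every $k$ there are integer matrices $\varphi$ and $\psi$, with $\varphi$ of size $n\times k$ and $n\leq462k$, such that the following holds. Let $\beta\colon G_1\times G_2\to G_3$ be any biadditive map of abelian groups, and extend it to polynomials by convolution. Then
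\[
  \psi\bigl(\beta(\varphi(\vv{g}),\varphi(\vv{h}))\bigr)=\bigl(\beta(g_i,h_i)\bigr)_{i=1}^k
  \qquad\text{for all }\vv{g}\in G_1^k,\ \vv{h}\in G_2^k.
\]
\end{corollary}

\begin{proof}
Expand the left side by biadditivity and apply \eqref{eq:matrices}.
\end{proof}

The corollary covers the multiplication of any ring, commutative or not, and the action of $\Z$ on a group of unknown order.

The \emph{subrank} of an $R$-algebra $B$ is the largest $k$ for which there are $R$-linear maps $\varphi,\varphi'\colon R^k\to B$ and $\psi\colon B\to R^k$ with $\psi(\varphi(\vv{a})\varphi'(\vv{b}))=\vv{a}*\vv{b}$ for all $\vv{a},\vv{b}\in R^k$.

\begin{corollary}\label{co:subrank}
Let $R$ be a nonzero commutative ring and let $f\in R[z]$ be monic of degree $d$. The subrank of $R[z]/(f)$ over $R$ is at least $\lfloor d/924\rfloor$ and at most $d$.
\end{corollary}

\begin{proof}
The upper bound holds because $\psi$ is surjective. For the lower bound let $k=\lfloor d/924\rfloor$ and use Th.~\ref{th:main}. The products $\varphi(\vv{a})\varphi(\vv{b})$ have degree less than $924k\leq d$, so they are not changed by reduction modulo $f$.
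\end{proof}

Thus the rings of cyclotomic integers, the integral group rings of cyclic groups and the rings $\Z[z]/(z^d)$ all have subrank proportional to their rank as $\Z$-modules. Taking $R=\F_q$ or $R=\Z/p^\ell\Z$, we recover the constant rate of \cite{BMN18,CCXY,CRX}. Our constant is worse than the ones obtained there, but the maps no longer depend on $R$ or $f$.

The monomial embeddings behind \eqref{eq:behrend} involve no cancellation. The next proposition shows that no embedding of this kind can reach the bound of Th.~\ref{th:main}.

\begin{proposition}\label{pr:nonnegative}
If \eqref{eq:matrices} has a solution of length $n$ with nonnegative real entries, then $k=o(n)$ as $n\to\infty$.
\end{proposition}

\begin{proof}
For each $i$ choose $s_i,t_i\in\{0,\dots,n-1\}$ with $\psi_{i,s_i+t_i}\varphi_{s_ii}\varphi_{t_ii}>0$. By nonnegativity,
\begin{equation}\label{eq:sumfree}
  s_j+t_l=s_i+t_i\quad\text{only if}\quad i=j=l.
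\end{equation}
All these sums lie in $[0,2n-2]$, so \eqref{eq:sumfree} remains true modulo $2n$. It also implies that each of the three sequences $(s_i)$, $(t_i)$ and $(s_i+t_i)$ has distinct terms.

Form a tripartite graph on three copies of $\Z/2n\Z$ as the union of the triangles $(x,\,x+s_i,\,x+s_i+t_i)$, taken over all $x$ and $i$. It has $6n$ vertices and $6nk$ edges. By \eqref{eq:sumfree} every edge lies in exactly one triangle. The theorem of Ruzsa and Szemer\'edi \cite{RS} says that a graph with this property has $o(n^2)$ edges.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

We have shown that $\rho_D(k,\Z)=\Theta(k)$ for every fixed $D$. Hence the requirement that a multiplication embedding work over all rings at once costs only a constant factor in its length. We have not determined this factor, and we do not claim that the dependence on $D$ is optimal.

\begin{problem}
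Determine the asymptotic behaviour of $\rho_2(k,\Z)/k$. Is it the same as that of $\max_p\rho_2(k,\F_p)/k$?
\end{problem}

Our proof establishes existence only. The approximation in Section~\ref{sec:approx} may produce very large coefficients, and we have given no bound for them.

\begin{problem}
Can integral embeddings of length $O(k)$ be constructed in polynomial time? Do they exist with coefficients bounded by an absolute constant?
\end{problem}

Finally, Corollary~\ref{co:subrank} needs an algebra generated by one element. This excludes the rings of integers of many number fields.

\begin{problem}
Is there a constant $c>0$ such that the ring of integers of every number field of degree $d$ has subrank at least $cd$ over $\Z$?
\end{problem}

\end{document}
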